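# A Weyl law for the decay rates of damped waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic distribution of the imaginary parts of the eigenfrequencies of the damped wave equation, on every closed Riemannian manifold and for almost every smooth damping. It is the distribution of the Birkhoff averages of the damping. Nothing is assumed about the geodesic flow. For systems the limit is the distribution of the Lyapunov exponents, which answers two questions of Klein for almost every real symmetric $C^k$ damping. An explicit system on $S^2$ shows that the general law does not hold for every damping.

## 1. Introduction

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d$. Let $a$ be a Lipschitz map from $M$ to the Hermitian $n\times n$ matrices; the scalar case is $n=1$. The eigenfrequencies of
$$(\partial_t^2-\Delta+2a\partial_t)v=0$$
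are the $\tau\in\mathbb C$ for which $-\Delta-\tau^2-2i\tau a$ is not invertible. The *decay rate* of $\tau$ is $-\operatorname{Im}\tau$. Counting with algebraic multiplicity, put
$$N_a(\lambda,\lambda';I)=\#\{\tau:\lambda\le\operatorname{Re}\tau<\lambda',\ -\operatorname{Im}\tau\in I\}.$$
With $c_M=(2\pi)^{-d}\operatorname{vol}(M)|S^{d-1}|$, Markus–Matsaev [MM] and Sjöstrand [S1] proved
$$N_a(0,\lambda;\mathbb R)=\frac{nc_M}{d}\lambda^d+O(\lambda^{d-1}).\tag{1}$$

Let $\varphi^s$ be the geodesic flow on $S^*M$, and $\mu$ the Liouville probability measure. Define the damping cocycle by
$$\partial_sG_s(\rho)=-a(\varphi^s\rho)G_s(\rho),\qquad G_0=\mathrm{Id}.$$
Let $-\gamma_1(\rho),\dots,-\gamma_n(\rho)$ be its Lyapunov exponents, and set
$$\nu_a(I)=\int\#\{j:\gamma_j(\rho)\in I\}\,d\mu(\rho).$$
For $n=1$, $\gamma_1$ is the Birkhoff average of $a$. The problem is whether the decay rates are distributed according to $\nu_a$, that is, whether
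$$N_a(0,\lambda;I)=\frac{c_M}{d}\nu_a(I)\lambda^d+o(\lambda^d)\quad\text{for intervals $I$ with }\nu_a(\partial I)=0.\tag{2}$$

### Previous results

- For smooth scalar $a$, Sjöstrand [S1] showed that almost all decay rates approach the convex hull of $\operatorname{supp}\nu_a$, and he found their mean. This gives (2) when $\nu_a$ is a point mass, for instance for ergodic flows. Anantharaman [A] and Gong [G] quantified this concentration for Anosov flows.
- When $\nu_a$ is not a point mass, scalar distribution laws were known, to my knowledge, only for periodic or integrable dynamics. Asch and Lebeau [AL] treat radially symmetric planar problems. Hitrik [Hi] treats Zoll manifolds. Hitrik and Sjöstrand [HiS] treat analytic integrable problems in dimension two, including damped waves on certain surfaces of revolution, between Diophantine levels.
- Klein [K] extended Sjöstrand's convex hull theorem to systems. For ergodic flows he asked whether all but $o(\lambda^{d-1})$ of the decay rates in a unit frequency window lie near the $\gamma_j$ (his Question 1), and whether they are equally distributed among the $\gamma_j$ (his Question 2).
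- Random perturbations are known to restore Weyl laws for non-selfadjoint operators [HaS, S2, BS, B]. Those laws are governed by the principal symbol. Here that symbol is real and carries no information about decay rates.

### Results

Say that $a$ *obeys the Weyl law* if there is $C$ such that, for all $r\ge1$ and all compact intervals $I$,
$$\limsup_{\lambda\to\infty}\lambda^{1-d}N_a(\lambda,\lambda+r;I)\le c_M(r+C\sqrt r)\,\nu_a(I).\tag{W}$$

This is a local strengthening of (2). Indeed, suppose $\nu_a(\partial I)=0$. The decay rates are bounded, so we may apply (W) to $I$ and to the two adjacent intervals, and compare with (1). This gives
$$|\lambda^{1-d}N_a(\lambda,\lambda+r;I)-c_Mr\nu_a(I)|\le C'\sqrt r\qquad(\lambda\ge\lambda_0(r)).$$
Summing over consecutive windows and letting $r\to\infty$ gives (2). It also gives
$$N_a(\lambda,\lambda+r;I)=(c_M\nu_a(I)+o(1))\,r\lambda^{d-1}\qquad\text{if } r\to\infty,\ r=o(\lambda).$$
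Finally, (W) gives directly
$$N_a(\lambda,\lambda+1;I)=o(\lambda^{d-1})\qquad\text{if $I$ is compact and }\nu_a(I)=0.\tag{3}$$

Let $\Lambda=\sqrt{-\Delta}$, with a real orthonormal eigenbasis $\Lambda e_k=\lambda_ke_k$. Consider the random damping
$$a=a^\circ+\operatorname{diag}(q_1,\dots,q_n),\qquad q_j=\sum_k\sigma_kX_{jk}e_k.\tag{4}$$
Here $a^\circ$ is any real symmetric Lipschitz damping, the $X_{jk}$ are independent real standard Gaussians, $\sigma_k>0$, and $\sum\sigma_k\|e_k\|_{C^1}<\infty$.

A subset of a separable Fréchet space is *prevalent* [HSY] if it contains a Borel set all of whose translates have full measure for one fixed Borel probability measure. This is the meaning of "almost every" below.

**Theorem 1.** Let $M$ be any closed connected Riemannian manifold.

(a) Let $n=1$. There is a nondecreasing function $\omega\to\infty$, depending only on $M$, such that (4) almost surely obeys the Weyl law whenever $\sigma_k\ge c(2+\lambda_k)^{-\omega(\lambda_k)}$ for some $c>0$. In particular, almost every $a\in C^\infty(M;\mathbb R)$ obeys the Weyl law.

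(b) Let $n\ge1$. If $\sigma_k\ge c(2+\lambda_k)^{-s}$ for some $c,s>0$, then (4) almost surely obeys the Weyl law. In particular, for each finite $k\ge1$, almost every real symmetric $C^k$ damping obeys it.

For ergodic flows, (3) and (2) are affirmative answers to Klein's two questions for these dampings.

Theorem 1 rests on a deterministic criterion. Let $A_a$ be the generator defined in §2. With $l=\lfloor\lambda\rfloor$, call $a$ *$K$-tame at $\lambda$* if
$$\operatorname{area}\{z:|z-l|\le l/2,\ \|(A_a-z)^{-1}\|>l^K\}\le l^{1-d}.$$

**Theorem 2.** If a Hermitian Lipschitz damping is $K$-tame at all large $\lambda$ for some $K\geq 0$, then it obeys the Weyl law.

Some hypothesis is necessary.

**Theorem 3.** On the round $S^2$ there are a polynomial, positive definite, real symmetric $3\times3$ damping $a$ and a number $\gamma_*$ such that $\nu_a((\gamma_*,\infty))>0$, while only finitely many eigenfrequencies have decay rate at least $\gamma_*$.

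I do not decide whether (2) holds for *every* scalar damping, or whether Klein's questions have affirmative answers for *every* smooth Hermitian damping when the flow is ergodic. The proof of Theorem 1(b) uses both real symmetry and the polynomial lower bound on $\sigma_k$.

### The method

The starting point is the idea in [G], which builds on [S1, A]. One averages the damping over a time $t\asymp\log\lambda$. The small measure of the deviating trajectories then becomes a small trace in a frequency window.

We apply this to a different deviation event: in the scalar case, that the past and future averages disagree. This event is rare for every flow. It follows that wave norms are almost log-convex over one time step $t$, outside $o(\lambda^{d-1})$ dimensions of a spectral subspace. As that subspace is invariant, convexity extends to any fixed multiple of the Ehrenfest time. Over such times a polynomial resolvent bound barely affects exponential rates. Randomness is used only to obtain that bound.

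## 2. Preliminaries

In the variables $w_\pm=\partial_tv\mp i\Lambda v$, the equation reads $\partial_tw=-iAw$ on $L^2(M;\mathbb C^n)^2$, where
$$A=A_a=A_0-iV,\qquad A_0=\begin{pmatrix}\Lambda&0\\0&-\Lambda\end{pmatrix},\qquad V=\begin{pmatrix}a&a\\a&a\end{pmatrix}.$$
The kernel and cokernel of this change of variables come from constants and affect only $\tau=0$. So the nonzero eigenvalues of $A$ are the nonzero eigenfrequencies, with multiplicity. Put $U(s)=e^{-isA}$, so that $\|U(s)\|\le e^{\|V\||s|}$.

The comparison theorem of [MM] implies the following. If a selfadjoint operator with compact resolvent has $c\lambda^d+O(\lambda^{d-1})$ eigenvalues in $[0,\lambda]$, then any bounded perturbation has $c\lambda^d+O(\lambda^{d-1})$ eigenvalues with real part in $[0,\lambda]$. Thus (1) holds in our generality.

Fix a Friedrichs quantization $\operatorname{op}$ of functions on $S^*M$ by operators of order zero. It satisfies $\operatorname{op}(1)=1$ and $\operatorname{op}(f)\ge0$ for $f\ge0$ (see [CdV]). Apply it entrywise to matrix symbols. Positive maps on commutative $C^*$-algebras are completely positive. Hence the matrix version is positive, satisfies $\|\operatorname{op}(f)\|\le\|f\|_\infty$, and extends to continuous symbols. Set
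$$\operatorname{Op}(f)=\operatorname{op}(f)\oplus\operatorname{op}(\check f),\qquad \check f(x,\xi)=f(x,-\xi).$$

Write $T\equiv T'$ if $T-T'$ is bounded from $H^{-1}$ to $L^2$. For smooth data, the standard calculus [Hö, §18.1] gives
$$\operatorname{Op}(f)\operatorname{Op}(g)\equiv\operatorname{Op}(fg),\qquad \operatorname{diag}(a,a)\equiv\operatorname{Op}(a),\qquad e^{isA_0}\operatorname{Op}(f)e^{-isA_0}\equiv\operatorname{Op}(f\circ\varphi^s).\tag{5}$$
The remainders, and the norm of $\operatorname{Op}(f)$ on $H^{-1}$, are controlled by $C^N$ norms of the symbols for a fixed $N$. The last remainder carries an extra factor $Ce^{C|s|}$. This follows from the commutator formula, Duhamel's formula, and $\|f\circ\varphi^s\|_{C^N}\le Ce^{C|s|}\|f\|_{C^N}$.

We also use the short-time trace formula [Hö, §29.1]. If $\chi$ is Schwartz and $\hat\chi$ is supported in a small fixed neighbourhood of $0$, then
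$$\operatorname{tr}\big(\chi(\Lambda-\lambda)\operatorname{op}(f)\big)=c_M\lambda^{d-1}\int\chi\int\operatorname{tr}f\,d\mu+O_\chi(\lambda^{d-2}\|f\|_{C^N}).\tag{6}$$

Put $S_s=G_s^*G_s$. Lipschitz norms include the sup norm.

**Lemma 4.** There is $\theta>0$ such that the following hold.

(i) If $a$ is smooth, not necessarily Hermitian, then $U(s)\equiv e^{-isA_0}\operatorname{Op}(G_s)$.

(ii) If $a$ is Lipschitz, $u\in H^1$ and $\lambda\ge1$, then
$$\big|\|U(s)u\|^2-\langle\operatorname{Op}(S_s)u,u\rangle\big|\le Ce^{C|s|}\lambda^{-\theta}\big(\|u\|+\|(A_0-\lambda)u\|\big)^2,$$
uniformly for bounded $\|a\|_{\rm Lip}$.

(iii) If $Z$ is a fixed interval of length $L\ge1$ and $\lambda$ is large, then every Lipschitz $f\ge0$ satisfies
$$\lambda^{1-d}\operatorname{tr}\big(1_{\lambda+Z}(A_0)\operatorname{Op}(f)\big)\le c_M(L+C_M\sqrt L)\int\operatorname{tr}f\,d\mu+C_Z\lambda^{-\theta}\|f\|_{\rm Lip}.$$

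*Proof.* (i) Split $V=V_{\rm d}+V_{\rm o}$ into its diagonal and off-diagonal blocks, and let $Y(s)=e^{-isA_0}\operatorname{Op}(G_s)$. By (5), $(\partial_s+iA_0+V_{\rm d})Y\equiv0$. Put
$$T=\begin{pmatrix}0&k\\-k&0\end{pmatrix},\qquad k=\tfrac i2\,a(1+\Lambda)^{-1}.$$
Then $T$ has order $-1$ and $i[A_0,T]\equiv-V_{\rm o}$. Hence $(\partial_s+iA)(1+T)Y\equiv0$, and Duhamel's formula gives (i).

(ii) Mollify $a$ at scale $\varrho$. This changes $U(s)$ and $G_s$ by $O(\varrho e^{C|s|})$. Each derivative of the mollified cocycle solves the same linear equation, with a source made of lower derivatives. So its $C^N$ norms, and all the remainders in (i), are at most $Ce^{C|s|}\varrho^{-N'}$ for a fixed $N'$. Since $Y^*Y\equiv\operatorname{Op}(S_s)$, the left side of (ii) is at most
$$Ce^{C|s|}\big(\varrho\|u\|+\varrho^{-N'}\|u\|_{H^{-1}}\big)\|u\|.$$
The spectral theorem gives $\lambda\|u\|_{H^{-1}}\le C(\|u\|+\|(A_0-\lambda)u\|)$. Take $\varrho=\lambda^{-1/(N'+1)}$.

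(iii) Only the first block contributes. Fix $\chi_0\ge0$ as in (6), with integral one. Convolve it with the indicator of the $\sqrt L$-neighbourhood of $Z$, and divide by $\int_{-\sqrt L}^{\sqrt L}\chi_0$. The result $\chi$ satisfies $\chi\ge1_Z$ and $\int\chi\le L+C_M\sqrt L$. Apply (6) to the mollification of $f$ at scale $\varrho=\lambda^{-1/(N+1)}$. Mollifying changes the trace by at most $C\varrho\|f\|_{\rm Lip}\operatorname{tr}\chi(\Lambda-\lambda)$. ∎

## 3. The deterministic theorem

Theorem 2 is the case $a_\lambda=a$ of the next proposition. The second case is needed for Theorem 1(a).

**Proposition 5.** Fix $K\ge0$, $r\ge1$ and $I=[\alpha,\beta]$. Let $\lambda\to\infty$ along a sequence. Let $a_\lambda$ be Hermitian, bounded in Lipschitz norm, and $K$-tame at $\lambda$. Suppose either that $a_\lambda=a$, or that $n=1$ and $a_\lambda\to a$ uniformly. Then
$$\limsup\lambda^{1-d}N_{a_\lambda}(\lambda,\lambda+r;I)\le c_M\big(r+C_M(1+\|a\|_\infty)\sqrt r\big)\nu_a(I).$$

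*Proof.* Below, $A,U,G$ belong to $a_\lambda$, while the $\gamma_j$ belong to $a$. Put $b=1+2\|a\|_\infty$, so that $\|V\|\le b$ for large $\lambda$. Let $E$ be the sum of the generalized eigenspaces being counted, $m=\dim E$, and $\Pi$ the orthogonal projection onto $E$.

Fix $0<\eta<1$ and set
$$t=c\log\lambda,\qquad J=\Big\lceil\frac{K+1}{c\eta}\Big\rceil,\qquad\varepsilon=\eta/J.$$
Here $c>0$ is so small that all errors $e^{Ct}\lambda^{-\theta}$ below tend to zero. The exponents $C$ in these errors depend only on $M$, $n$, $I$ and the Lipschitz bound.

For almost every $\rho$ there is a basis $v_1,\dots,v_n$ of $\mathbb C^n$ such that, uniformly in the coefficients $c_j$,
$$\Big|G_{\pm t}(\rho)\sum c_jv_j\Big|^2=e^{o(t)}\sum|c_j|^2e^{\mp2\gamma_j(\rho)t}.\tag{7}$$
In the scalar case this follows from Birkhoff's theorem and uniform convergence. If $a_\lambda=a$, the two-sided Oseledets theorem [O] provides a basis with $s^{-1}\log|G_sv_j|\to-\gamma_j$ and $s^{-1}\log|\det G_s|\to-\sum\gamma_j$ as $s\to\pm\infty$. The matrix with columns $e^{\gamma_js}G_sv_j$ then has norm and absolute determinant $e^{o(|s|)}$. So its inverse also has norm $e^{o(|s|)}$, which is (7).

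**Step 1: traces on $E$.** Choose an orthonormal basis $w_1,\dots,w_m$ of $E$ in which $A|_E$ is upper triangular, with diagonal $\tau_j$. For $k<j$,
$$\langle Aw_j,w_k\rangle=\langle(A-A^*)w_j,w_k\rangle.$$
Hence $\|(A-\tau_j)w_j\|\le2b$. Since $|\operatorname{Im}\tau_j|\le b$,
$$\|(A_0-\operatorname{Re}\tau_j)w_j\|\le4b.\tag{8}$$

Let $\Pi_R=1_{[\lambda-R,\lambda+r+R]}(A_0)$. By (8), $\|(1-\Pi_R)\Pi\|_{\rm HS}\le4b\sqrt m/R$. For $0\le f\le1$, the triangle inequality for $\|\operatorname{Op}(f)^{1/2}\Pi\|_{\rm HS}$ gives
$$\big(\operatorname{tr}\Pi\operatorname{Op}(f)\big)^{1/2}\le\big(\operatorname{tr}\Pi_R\operatorname{Op}(f)\big)^{1/2}+4b\sqrt m/R.\tag{9}$$
Taking $f=1$ and $R=8b$ shows that $m=O(\lambda^{d-1})$.

**Step 2: growth on $E$.** The spectrum of $A|_E$ lies in the rectangle $[\lambda,\lambda+r]-iI$. Let $\Gamma$ be the curve at distance $\eta$ from this rectangle. For $z$ within $\eta/2$ of $\Gamma$,
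$$\|A|_E-z\|_{\rm HS}^2\le Cm,\qquad|\det(A|_E-z)|\ge(\eta/2)^m.$$
Apply the arithmetic–geometric mean inequality to the $m-1$ largest singular values. This gives $\|(A|_E-z)^{-1}\|\le e^{C_\eta m}$.

By tameness, this norm is at most $\lambda^K$ outside a set of area $O(\lambda^{1-d})$. Its logarithm is subharmonic. Averaging over discs of radius $\eta/2$ and using $m=O(\lambda^{d-1})$, we get $\|(A|_E-z)^{-1}\|\le C_\eta\lambda^K$ on $\Gamma$. For large $\lambda$ and all $s\ge0$, Cauchy's formula yields
$$\|U(s)|_E\|\le\lambda^{K+1}e^{-(\alpha-\eta)s},\qquad\|U(-s)|_E\|\le\lambda^{K+1}e^{(\beta+\eta)s}.\tag{10}$$

**Step 3: log-convexity over one time step.** Define
$$D(\rho)=\max_{|v|=1}\log\frac1{|G_t(\rho)v|\,|G_{-t}(\rho)v|},\qquad h=\min\{1,(D-\varepsilon t)_+\}.$$
By (7) and Cauchy–Schwarz, $D\le o(t)$ almost everywhere. Thus $\int h\,d\mu\to0$. Also $\|h\|_{\rm Lip}\le Ce^{Ct}$. Use (9) and Lemma 4(iii), letting first $\lambda$ and then $R$ tend to infinity. We obtain
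$$\operatorname{tr}\Pi\operatorname{Op}(h)=o(\lambda^{d-1}).$$

By (8), the quadratic form $\|(A_0-\lambda)u\|^2$ has trace $O(\lambda^{d-1})$ on $E$. Discarding the large eigenvalues of these two nonnegative forms leaves a subspace $E_1\subset E$, of codimension $o(\lambda^{d-1})$, on which
$$\langle\operatorname{Op}(h)u,u\rangle\le\tfrac12\|u\|^2,\qquad\|(A_0-\lambda)u\|\le e^t\|u\|.$$
Since $\|U(\pm t)u\|\ge e^{-bt}\|u\|$, Lemma 4(ii) gives
$$\langle\operatorname{Op}(S_{\pm t})u,u\rangle\le2\|U(\pm t)u\|^2\qquad(u\in E_1).\tag{11}$$

Where $h<1$ we have $D<\varepsilon t+1$. So for every $y>0$, on all of $S^*M$,
$$(1-h)\,\mathrm{Id}\le\tfrac12e^{\varepsilon t+1}(yS_t+y^{-1}S_{-t}).$$
Quantize this inequality, test it on $u\in E_1$, use (11), and optimize in $y$. For large $\lambda$ the result is
$$\|u\|^2\le e^{2\varepsilon t}\|U(t)u\|\,\|U(-t)u\|\qquad(u\in E_1).\tag{12}$$

**Step 4: beyond the Ehrenfest time.** Each $U(s)$ is a bijection of $E$, and $J$ is fixed. Hence
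$$E_2=\{u\in E:U(jt)u\in E_1\text{ for all integers }|j|\le J\}$$
has codimension $o(\lambda^{d-1})$ in $E$.

For $0\ne u\in E_2$ put $y_j=\log\|U(jt)u\|$. By (12), $y_{j+1}-2y_j+y_{j-1}\ge-2\varepsilon t$ for $|j|\le J$. Sum twice, then use (10) and $(K+1)\log\lambda\le J\eta t$:
$$J(y_1-y_0)-J^2\varepsilon t\le y_J-y_0\le-J(\alpha-2\eta)t.$$
The same argument applies to negative times. As $J\varepsilon=\eta$, we conclude that for $u\in E_2$,
$$\|U(t)u\|\le e^{-(\alpha-3\eta)t}\|u\|,\qquad\|U(-t)u\|\le e^{(\beta+3\eta)t}\|u\|.\tag{13}$$
The factor $\lambda^{K+1}$ of (10) has disappeared, at a time where Lemma 4 is effective.

**Step 5: counting.** Put
$$W=e^{2(\alpha-3\eta)t}S_t+e^{-2(\beta+3\eta)t}S_{-t},\qquad f=(1+W/t)^{-1}.$$
Then $0\le f\le1$, $1-f\le W/t$, and $\|f\|_{\rm Lip}\le Ce^{Ct}$. By (11) and (13), $\langle\operatorname{Op}(W)u,u\rangle\le4\|u\|^2$ on $E_2$. Therefore
$$\operatorname{tr}\Pi\operatorname{Op}(f)\ge(1-4/t)\dim E_2=m-o(\lambda^{d-1}).$$

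Let $I'=[\alpha-3\eta,\beta+3\eta]$. By (7), at almost every $\rho$ the form $W$ is exponentially large in $t$ on the span of those $v_j$ with $\gamma_j\notin I'$. The min–max principle and the reverse Fatou lemma give
$$\limsup\int\operatorname{tr}f\,d\mu\le\nu_a(I').$$

Write $x=\limsup m\lambda^{1-d}<\infty$ and $L=r+2R$. Then (9) and Lemma 4(iii) give
$$\sqrt x\le\big(c_M(L+C_M\sqrt L)\,\nu_a(I')\big)^{1/2}+4b\sqrt x/R.$$
Take $R=8b\sqrt r$ and let $\eta\to0$. This proves the proposition, with a larger $C_M$. ∎

## 4. A polynomial resolvent bound for random damping

The use of complex symmetry, approximate delta potentials and reduction to small singular vectors comes from Sjöstrand [S2]. We need a polynomial bound, and the following lemma supplies it. The one-variable averaging in its proof is familiar from the theory of random Schrödinger operators.

**Lemma 6.** Let $L=L^T$ be a complex square matrix. Let $v_1,\dots,v_p$ be complex vectors with $\sum_\alpha|v_\alpha^Tu|^2\ge\kappa^2|u|^2$ for all $u$. Let $X_\alpha$ be independent real standard Gaussians, and put $L_X=L+\sum X_\alpha v_\alpha v_\alpha^T$. Then, for $Y>0$, the least singular value satisfies
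$$\mathbb P\big(s_{\min}(L_X)<\kappa^2/(2pY)\big)\le p^2/Y.$$

*Proof.* By approximation and Fatou's lemma we may assume that $L$ is invertible. Then $D=\det L_X$ is almost surely nonzero, and it is affine in each $X_\alpha$.

For complex $c_0,c_1$ and a standard Gaussian $X$, we have $\mathbb P(|c_1|>Y|c_0+c_1X|)\le1/Y$. Apply this conditionally to $D$ and to each $\partial_\alpha D$. With probability at least $1-p^2/Y$,
$$|\partial_\alpha D|\le Y|D|,\qquad|\partial_\beta\partial_\alpha D|\le Y|\partial_\alpha D|\qquad\text{for all $\alpha$ and all }\beta\ne\alpha.$$

Put $g_{\alpha\beta}=v_\alpha^TL_X^{-1}v_\beta$. By symmetry $g_{\alpha\beta}=g_{\beta\alpha}$, so
$$\frac{\partial_\alpha D}D=g_{\alpha\alpha},\qquad\frac{\partial_\beta\partial_\alpha D}D=g_{\alpha\alpha}g_{\beta\beta}-g_{\alpha\beta}^2.$$
Thus every $|g_{\alpha\beta}|\le\sqrt2\,Y$, and the matrix $(g_{\alpha\beta})$ has norm at most $\sqrt2\,pY$. The matrix with rows $v_\alpha^T$ has a left inverse of norm at most $1/\kappa$. Hence $\|L_X^{-1}\|\le\sqrt2\,pY/\kappa^2$. ∎

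Write $\underline\sigma(R)=\min\{1,\min_{\lambda_k\le R}\sigma_k\}$.

**Proposition 7.** There is $B=B(d)$ such that, for the damping (4), all large $\lambda$, and $|z-\lambda|\le\lambda/2$,
$$\mathbb P\Big(\|a\|_\infty\le\lambda\ \text{ and }\ \|(A_a-z)^{-1}\|>\lambda^B/\underline\sigma(\lambda^B)\Big)\le\lambda^{-d-3}.$$

*Proof.* The exponents $B_1,\dots,B_5$ below are chosen in this order and depend only on $d$.

**Small singular vectors.** Let $a'$ be real symmetric with $\|a'\|_\infty\le2\lambda$, and put $P=-\Delta-z^2-2iza'$. Let $F$ be the span of the eigenvectors of $P^*P$ with eigenvalue at most $1$. Since $P^*\bar u=\overline{Pu}$, the corresponding space for $PP^*$ is $\bar F$. Thus $P:F\to\bar F$ has norm at most $1$, and $P:F^\perp\cap H^2\to\bar F^\perp$ has an inverse of $L^2$ norm at most $1$.

Suppose $\|u\|_{L^s}\le Y\|u\|_2$ on $F$, for some $2\le s<\infty$. The same then holds on $\bar F$. Elliptic regularity for $-\Delta u=Pu+(z^2+2iza')u$ gives $\|u\|_{W^{2,s}}\le C\lambda^2Y\|u\|_2$ on $F$. Starting from $s=2$ and using the Sobolev embedding finitely many times, we obtain
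$$\|u\|_{C^1}\le\lambda^{B_1}\|u\|_2\qquad(u\in F).\tag{14}$$

Choose a $\lambda^{-B_1-1}$-dense set $\mathcal X\subset M$, independent of $a'$, with $p:=n|\mathcal X|\le\lambda^{B_2}$. By (14), with $\kappa=\frac12\operatorname{vol}(M)^{-1/2}$,
$$\sum_{x\in\mathcal X}|u(x)|^2\ge\kappa^2\|u\|_2^2\qquad(u\in F).\tag{15}$$
Choose $B_3$ so that $\kappa^2/(4p^3\lambda^{d+3})\ge2\lambda^{-B_3}$.

**Splitting off point perturbations.** Put $\varrho=\lambda^{-B_4}$, where $B_4=2B_1+B_2+B_3+2$. For $x\in\mathcal X$ take a standard smooth bump of integral one and radius $\varrho$ about $x$. Let $\psi_x$ be its projection onto frequencies $\lambda_k\le\varrho^{-2}$. By the Sobolev embedding, the projection changes the bump by $O(\varrho^\infty)$ in sup norm. So
$$\|\psi_x\|_\infty\le C\varrho^{-d},\qquad\Big|\int\psi_xg-g(x)\Big|\le C\varrho\|g\|_{C^1}.\tag{16}$$

Let $E_{jj}$ be the diagonal matrix units. With independent standard Gaussians $X_{x,j}$, set
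$$q'=\delta\sum_{x,j}X_{x,j}\psi_xE_{jj},\qquad\delta=\lambda^{-B_5}\underline\sigma(\varrho^{-2}).$$
The covariance of $q'$ is supported on frequencies at most $\varrho^{-2}$, and its norm is at most $C\delta^2p\varrho^{-2d}$. For large $B_5$ it is therefore dominated by the covariance of (4). Hence $a$ has the law of $a'+q'$, where $a'$ is real symmetric and independent of the $X_{x,j}$.

Except with probability $O(\lambda^{-\infty})$, all $|X_{x,j}|\le\lambda$. On this event, if $B_5$ is large enough, $Q=-2izq'$ satisfies
$$\|Q\|\le\tfrac12,\qquad\|Q\|^2\le|z|\,\delta\,\lambda^{-B_3-1}.\tag{17}$$
In particular $\|a\|_\infty\le\lambda$ then implies $\|a'\|_\infty\le2\lambda$. We condition on such an $a'$.

**Inversion.** View $P+Q$ as a block operator from $F\oplus F^\perp$ to $\bar F\oplus\bar F^\perp$. Its lower right block has an inverse of norm at most $2$. Its off-diagonal blocks have norm at most $\|Q\|$. If $F=0$, this already bounds the inverse.

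Otherwise take an orthonormal basis $(u_k)$ of $F$, and use $(\bar u_k)$ for $\bar F$. The upper left block is the symmetric matrix $\big(\int u_k^T(P+Q)u_{k'}\big)$. Let $v_{x,j}$ be the vector whose $k$-th entry is the $j$-th component of $u_k(x)$. By (14), (16) and (17), the Schur complement equals
$$-2iz\delta\Big(L+\sum_{x,j}X_{x,j}v_{x,j}v_{x,j}^T+O(\lambda^{-B_3-1})\Big).$$
Here $L=L^T$ is independent of the $X_{x,j}$, and the error is in operator norm.

By (15), Lemma 6 applies with $Y=2p^2\lambda^{d+3}$. Outside an event of probability at most $\frac12\lambda^{-d-3}$, the matrix in parentheses has least singular value at least $\lambda^{-B_3}$. Then $P_a=P+Q$ satisfies $\|P_a^{-1}\|\le C\lambda^{B_3}/\delta$.

Finally, with $u=w_++w_-$, the equation $(A_a-z)w=f$ is equivalent to
$$P_au=z(f_++f_-)+\Lambda(f_+-f_-),\qquad z(w_+-w_-)=\Lambda u-(f_+-f_-).$$
Since $P_a=\Lambda^2+O(\lambda^2)$, its inverse maps $L^2\to H^2$ and $H^{-2}\to L^2$ with norm at most $C\lambda^2(1+\|P_a^{-1}\|)$. By interpolation the same holds for $H^{-1}\to H^1$. Thus $\|(A_a-z)^{-1}\|\le C\lambda^{B_3+3}/\delta$, which proves the proposition. ∎

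## 5. Proof of Theorem 1

Apply Fubini's theorem and Markov's inequality to Proposition 7 at an integer $\lambda=l$. The probability that $\|a\|_\infty\le l$ and that
$$\operatorname{area}\{z:|z-l|\le l/2,\ \|(A_a-z)^{-1}\|>l^B/\underline\sigma(l^B)\}\le l^{1-d}\tag{18}$$
fails is at most $l^{-2}$. By the Borel–Cantelli lemma, almost surely (18) holds for all large $l$.

**Part (b).** Here (18) makes $a$ $K$-tame at all large $\lambda$, with $K=B+Bs+1$. Theorem 2 applies.

**Part (a).** Now $K$ must be allowed to grow. Write $I^\delta$ for the closed $\delta$-neighbourhood of $I$. We claim that for each integer $K\ge1$ there is an integer $l_K$ such that
$$\lambda^{1-d}N_a(\lambda,\lambda+r;I)\le c_M\big(r+C_M(1+\|a\|_\infty)\sqrt r\big)\nu_a(I^{1/K})+1/K\tag{19}$$
whenever

- $\lambda\ge l_K$ and $r\in\{1,\dots,K\}$;
- $a$ is scalar, $\|a\|_{\rm Lip}\le K$, and $a$ is $K$-tame at $\lambda$;
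- $I$ is a compact interval with endpoints in $K^{-1}\mathbb Z\cap[-K,K]$.

If not, there are counterexamples $a_\lambda$ along a sequence $\lambda\to\infty$. After passing to a subsequence, $r$ and $I$ are fixed and, by Arzelà–Ascoli, $a_\lambda\to a$ uniformly. The Birkhoff averages of $a$ and $a_\lambda$ differ by at most $\|a-a_\lambda\|_\infty$, so eventually $\nu_a(I)\le\nu_{a_\lambda}(I^{1/K})$. This contradicts Proposition 5 and proves the claim.

Take the $l_K$ strictly increasing. Let $K(\lambda)$ be the largest $K$ with $l_K\le\lambda$, or $1$ if there is none. Define
$$\omega(R)=\sqrt{K(R^{1/B})}.$$
The hypothesis on $\sigma_k$ gives $l^B/\underline\sigma(l^B)\le l^{K(l)}$ for large $l$. So almost surely $a$ is $K(\lambda)$-tame at every large $\lambda$.

Given $r$ and $I$, apply (19) with $K=K(\lambda)$, with $\lceil r\rceil$, and with the smallest admissible interval containing $I$. Since $\nu_a(I^{2/K})\to\nu_a(I)$, this gives (W).

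**Prevalence.** The tameness conditions define Borel sets, because $(a,z)\mapsto\|(A_a-z)^{-1}\|^{-1}$ is continuous. For $\sigma_k=(2+\lambda_k)^{-\omega(\lambda_k)}$, the series in (4) converges almost surely in $C^\infty$. For $\sigma_k=(2+\lambda_k)^{-s}$ with $s$ large, it converges with any prescribed finite number of derivatives. These laws do not depend on $a^\circ$, which is arbitrary. ∎

Theorem 1 yields a converse to Sjöstrand's concentration theorem.

**Corollary 8.** Suppose that some smooth function on $M$ has a Birkhoff average that is not almost everywhere constant. Then, for almost every smooth scalar damping, a positive proportion of the decay rates stays a positive distance above the mean of $a$, and likewise below it.

*Proof.* The functions with constant Birkhoff average form a proper closed subspace. Its complement is prevalent, as one sees by using a Gaussian on a transversal line. An intersection of two prevalent sets is prevalent [HSY]. For $a$ outside the subspace, $\nu_a$ charges both sides of its mean, which is the mean of $a$. Apply (2). ∎

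## 6. Proof of Theorem 3

Let $S^2\subset\mathbb R^3$. For small $\epsilon>0$ and $\zeta\in\mathbb C\setminus\{0\}$, define functions $p,q$ and a matrix $a_\zeta$ by
$$p\pm\tfrac{3i}4q=\epsilon\zeta^{\pm1}(x_1\pm ix_2)^2,\qquad a_\zeta(x)=(1+p)\,\mathrm{Id}+(\tfrac35+q)(2xx^T-\mathrm{Id}).$$
Then $a=a_1$ is polynomial, real symmetric and positive definite. We take $\gamma_*=1+\epsilon/4$.

**Every eigenvalue $\tau$ of $A_{a_1}$ is an eigenvalue of every $A_{a_\zeta}$.** For $\zeta=e^{2i\vartheta}$ we have $a_\zeta(x)=R^{-1}a_1(Rx)R$, where $R$ is the rotation by $\vartheta$ about the $x_3$-axis. So the holomorphic family $A_{a_\zeta}-\tau$ of Fredholm operators of index zero is noninvertible on the unit circle. By the analytic Fredholm theorem it is nowhere invertible.

**The monodromy.** Along a great circle $x(s)$ with unit normal $\mathbf n$, use the periodic frame $(x,\dot x,\mathbf n)$. In this frame the cocycle of $a_\zeta$ has generator
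$$-(1+p)\,\mathrm{Id}+\begin{pmatrix}-\kappa&1&0\\-1&\kappa&0\\0&0&\kappa\end{pmatrix},\qquad\kappa=\tfrac35+q.$$
For constant $p,q$ its eigenvalues are $-1-p\pm i\sqrt{1-\kappa^2}$ and $-1-p+\kappa$. The first two equal $-1\pm\frac45i-(p\pm\frac{3i}4q)+O(q^2)$.

At $p=q=0$ the three eigenvalues of $G_{2\pi}$ are distinct. By Duhamel's formula, the first-order change of each exponent under a time-dependent perturbation is the time average of the corresponding change for constant perturbations. The average of $(x_1\pm ix_2)^2$ over the circle is $-\frac12(\mathbf n_1\pm i\mathbf n_2)^2$.

Put $\epsilon'=\epsilon\max(|\zeta|,|\zeta|^{-1})$. For small $\epsilon'$, the eigenvalues of $G_{2\pi}$ are therefore $e^{2\pi\xi_\pm}$ and $e^{2\pi\xi_0}$, where, uniformly in $\mathbf n$,
$$\xi_\pm=-1\pm\tfrac45i+\tfrac\epsilon2\zeta^{\pm1}(\mathbf n_1\pm i\mathbf n_2)^2+O(\epsilon'^2),\qquad\xi_0=-\tfrac25+O(\epsilon').\tag{20}$$
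For $\zeta=1$, two of the $\gamma_j$ equal $1+\frac\epsilon2(\mathbf n_2^2-\mathbf n_1^2)+O(\epsilon^2)$. They exceed $\gamma_*$ where $\mathbf n_2^2-\mathbf n_1^2>\frac34$. Hence $\nu_a((\gamma_*,\infty))>0$.

**The spectrum.** Suppose that infinitely many eigenfrequencies $\tau_k$ have decay rate at least $\gamma_*$. Using the symmetry $\tau\mapsto-\bar\tau$ and passing to a subsequence, we may assume
$$\operatorname{Re}\tau_k\to+\infty,\qquad-e^{-2\pi i\tau_k}\to w,\qquad0<|w|\le e^{-2\pi\gamma_*}.$$

Fix $\zeta$, and let $u_k$ be corresponding unit eigenvectors of $A_{a_\zeta}$. They tend to zero in $H^{-1}$, since $\|(A_0-\tau_k)u_k\|$ is bounded. The eigenvalues of $\Lambda$ are $j+\frac12+O(1/j)$, so $e^{-2\pi iA_0}\equiv-1$. Lemma 4(i) now gives $\operatorname{Op}(G_{2\pi}-w)u_k\to0$. By (5), the symbol $G_{2\pi}-w$ cannot be everywhere invertible.

So for every $\zeta$, the same number $w$ is a monodromy eigenvalue of $a_\zeta$ on some great circle. The three branches in (20) stay in disjoint small discs. Hence $w$ lies on the same branch for all $\zeta$ with $\epsilon'$ small, and its modulus excludes $\xi_0$.

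If the branch is $\xi_\pm$, choose $\zeta=\epsilon^{\pm1/3}$, so that $\epsilon'=\epsilon^{2/3}$. Then (20) gives
$$-\frac1{2\pi}\log|w|=1+O(\epsilon^{4/3}).$$
For small $\epsilon$ this is less than $\gamma_*$, a contradiction. ∎
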